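\documentclass[letterpaper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\usepackage[bookmarks=false]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{consequence}[theorem]{Consequence}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\ket}[1]{\lvert #1\rangle}
\newcommand{\bra}[1]{\langle #1\rvert}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bH}{\bar H}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sU}{\mathsf{U}}
\newcommand{\sI}{\mathsf{I}}
\newcommand{\sP}{\mathsf{P}}
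\newcommand{\sW}{\mathsf{W}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\size}{size}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title{Spectral gaps and deterministic counting:\\ Colorings with $\Delta+2$ colors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Deterministic approximate counting for spin systems has largely rested on
correlation decay or on the absence of complex zeros. We show that a spectral
gap is enough. If the Glauber dynamics of a permissive spin system on an
$n$-vertex graph of bounded degree has gap $\Omega(1/n)$ under all boundary
conditions, then its partition function has a deterministic fully polynomial
time approximation scheme (FPTAS).

Combining this with a recent inequality of Mizgerd, we obtain an FPTAS for
counting the $q$-colorings of any graph of maximum degree $\Delta$ whenever
$q\ge\Delta+2$. Earlier deterministic algorithms for general graphs needed more
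than $1.8\Delta$ colors, and the problem is NP-hard when $3\le q<\Delta$. We
also obtain an FPTAS for the anti-ferromagnetic Potts model asymptotically up
to its uniqueness threshold.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\subsection{Background and related work}
There are three standard ways of saying that a spin system is in its
high-temperature phase: correlations decay, the partition function has no
zeros near the physical parameters, and the Glauber dynamics mixes rapidly.
The first two lead to deterministic counting algorithms, through the methods of
Weitz~\cite{Weitz} and of Barvinok~\cite{Barvinok} and Patel and
Regts~\cite{PR}. Liu, Sinclair and Srivastava~\cite{LSS} connected them by
carrying proofs of strong spatial mixing into the complex plane. More recently,
coupling independence was shown to give both an FPTAS~\cite{CFGZZ} and
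zero-freeness~\cite{SS}.

These methods control the \emph{sum} of the influences on a vertex. Rapid mixing
asks for less, since a bound on the largest \emph{eigenvalue} of the influence
matrix suffices~\cite{ALO,CLV}. The difference is real. Uniform independent
sets of trees have Glauber gap $\Omega(1/n)$~\cite{EHSV}, although spatial
mixing fails on regular trees of degree at least six. This leaves the question
of whether a spectral gap alone gives a deterministic algorithm. We show that
it does.

A \emph{spin system} on a graph $G=(V,E)$ of maximum degree at most $\Delta$ is
given by rational weights $\lambda_v:[q]\to\{0\}\cup[b,1]$ and
$A_e:[q]^2\to\{0\}\cup[b,1]$, where $b>0$. Its partition function is
\[
Z=\sum_{x\in[q]^V}\ \prod_{v\in V}\lambda_v(x_v)\prod_{uv\in E}A_{uv}(x_u,x_v).
\]
Let $W\subseteq V$ and let $\tau\in[q]^{V\setminus W}$ be any boundary
condition. The weight of $x\in[q]^W$ is the product of those factors that
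involve a vertex of $W$. We write $Z_{W,\tau}$ for the total weight and
$\mu_{W,\tau}$ for the corresponding distribution. The system is
\emph{permissive} if $Z_{\{v\},\tau}>0$ for all $v$ and $\tau$. A greedy
assignment then shows that every $Z_{W,\tau}$ is positive. The system has
\emph{uniform gap} $\gamma\in(0,1]$ if, under every $\mu_{W,\tau}$ and for
every function $f$,
\begin{equation}\label{eq:gap}
\gamma\Var f\le\sum_{v\in W}\E\,\Var\bigl(f\mid x_{W\setminus v}\bigr).
\end{equation}
Equivalently, the Glauber dynamics for $\mu_{W,\tau}$ has gap at least
$\gamma/|W|$.

\begin{theorem}\label{thm:main}
Fix $q,\Delta,b$ and $\gamma$. There is a deterministic algorithm which, given a
permissive spin system with uniform gap $\gamma$ and a number
$\varepsilon\in(0,1)$, approximates $Z$ within a factor $1\pm\varepsilon$ in
time polynomial in the size of the input and in $1/\varepsilon$.
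\end{theorem}

\begin{remark}\label{rem:SI}
Suppose that all the $\mu_{W,\tau}$ are connected under single-site moves and
are \emph{spectrally independent}, meaning that
$\Var\sum_vf_v(x_v)\le\eta\sum_v\Var f_v(x_v)$ for a fixed $\eta$. In a
permissive system every positive marginal is bounded below in terms of
$q,\Delta,b$. The theorem of Chen, Liu and Vigoda~\cite{CLV} therefore gives a
uniform gap $\gamma=\gamma(q,\Delta,b,\eta)$, and Theorem~\ref{thm:main}
applies.
\end{remark}

\subsection{Algorithmic implications for the problem of counting colorings}
The benchmark for deterministic counting is the number of proper $q$-colorings.
Jerrum~\cite{Jerrum} gave a randomized algorithm for $q\ge2\Delta$, and
in~\cite{LSS} this bound was reached deterministically. Bencs, Berrekkal and
Regts~\cite{BBR} lowered it to $1.998\Delta$. The best previous bounds for
general graphs are due to Chen, Feng, Guo, Zhang and Zou~\cite{CFGZZ}. They
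obtain an FPTAS for $q\ge(11/6-\varepsilon_0)\Delta$, with a small absolute
$\varepsilon_0$, and for $q\ge1.809\Delta$ when $\Delta\ge125$. Yin and
Zhang~\cite{YZ} treat unbounded degrees when $q>(2+\delta)\Delta$.

Randomized algorithms have meanwhile moved far ahead. Boban et
al.~\cite{Boban} proved optimal mixing for $q\ge(1+\delta)\Delta$ and large
$\Delta$. Mizgerd~\cite{Miz} proved rapid mixing for all $q\ge\Delta+2$, a
result that he reports was also obtained by Shao and Shi. For $3\le q<\Delta$,
approximation is NP-hard~\cite{GSV,GGHSV}. Theorem~\ref{thm:main} lets a
deterministic algorithm cover the whole range in which the Glauber dynamics is
guaranteed to be irreducible.

\begin{theorem}\label{thm:colorings}
Fix integers $q\ge\Delta+2$. There is an FPTAS for counting the proper
$q$-colorings of graphs of maximum degree at most $\Delta$. More generally, for
fixed $q$ there is an FPTAS for counting list colorings with lists
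$L(v)\subseteq[q]$ satisfying $|L(v)|\ge\deg(v)+2$.
\end{theorem}

The anti-ferromagnetic Potts model gives weight $w\in(0,1]$ to each
monochromatic edge. For $q\ge3$ it is NP-hard to approximate when
$q<(1-w)\Delta$~\cite{GGHSV}.

\begin{theorem}\label{thm:potts}
Fix $\delta>0$ and a rational $w\in(0,1]$. For all fixed
$\Delta\ge\Delta_0(w,\delta)$ and $q\ge(1+\delta)(1-w)\Delta$, there is an
FPTAS for the Potts partition function on graphs of maximum degree at most
$\Delta$.
\end{theorem}

\begin{remark}
We do not treat colorings with $q\in\{\Delta,\Delta+1\}$, and we prove nothing
about complex zeros. The exponent of the running time depends on the fixed
parameters and is very large.
\end{remark}

\subsection{Technical overview}
The algorithm is classical, but it is best described in the language of quantum
spin systems. The vector $\Omega$ of square roots of Gibbs probabilities is the
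ground state of a local Hamiltonian, whose gap is the gap of the Glauber
dynamics (see, e.g.,~\cite{ATS}). The argument has three parts.

\emph{Cooling} (Section~\ref{sec:cool}). We construct a local circuit of
constant depth that fixes $\Omega$ and reduces the energy of every state by a
constant factor. The circuit detects excitations, freezes the spins around
them, and later releases those spins. Each such event is called a jump, and is
recorded in an auxiliary qubit. The main step is to turn \eqref{eq:gap} into an
inequality that involves only nearby pairs of terms of the Hamiltonian.

\emph{Counting histories} (Sections~\ref{sec:degree} and~\ref{sec:hist}).
Repeated cooling encodes a state in its history of jumps. We show that after
$O(\log n)$ steps, all but an inverse polynomial part of the remaining history
lies in an explicit set of polynomial size. This gives coordinates in which
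local operators are matrices of polynomial dimension.

\emph{Correcting errors} (Section~\ref{sec:alg}). We add vertices one at a time
and maintain these matrices to accuracy $\delta$. Adding a vertex calls for
larger matrices than we hold, and the circuit rebuilds them, but at first sight
it multiplies the error by a polynomial. We therefore begin by adjusting the
matrices so that they obey the Pauli relations to accuracy $\delta^2$. Since
the circuit cools \emph{every} state, the first-order error then extends to an
approximate derivation of the full matrix algebra. Such a derivation is nearly
a commutator, that is, a change of basis, and so it does not affect the
answer. The new error is $n^{O(1)}\delta^2$, which is less than $\delta$.

\subsubsection{Comparison with earlier methods}
Methods based on correlation decay or zeros show that distant parts of the
graph can be ignored. Our algorithm keeps information about every vertex at
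all times, and all of its estimates are in Euclidean or operator norm.

Several ingredients have precedents. Cooling by local jumps is due to
Verstraete, Wolf and Cirac~\cite{VWC}, and Gily\'en and Sattath~\cite{GS} use a
uniform gap for a related purpose. Local inequalities that certify a gap go
back to Knabe~\cite{Knabe}. Lemma~\ref{lem:jackson} adapts the eigenvalue
argument of Alev and Lau~\cite{AL}, and Lemma~\ref{lem:weighted} is an estimate
of Combes--Thomas type~\cite{CT}. The commutator expansion in
Lemma~\ref{lem:mono} is as in~\cite{AKL}. The averaging in
Lemma~\ref{lem:inner} is the linear form of Kazhdan's stability
argument~\cite{Kaz}. Maintaining a small subspace while adding sites is in the
spirit of Landau, Vazirani and Vidick~\cite{LVV}.

\section{Spin systems: Preliminaries}\label{sec:prelim}
Throughout, $n=|V|$ and $\ell=\lceil\log_2n\rceil$. The letters $c,C$ denote
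positive constants that may change from line to line. They depend on
$q,\Delta,b,\gamma$ and on auxiliary constants already chosen, but never on
$n$. We write $B_r(X)$ for the set of vertices within distance $r$ of $X$.
Distances may be measured in any supergraph of maximum degree $\Delta$. We
assume that $q$ is a power of two, by adding copies of spin $1$ that have
vertex weight zero. For operators, $\re A=(A+A^*)/2$.

\subsection{The Hamiltonian}
In $(\mathbb{C}^q)^{\otimes V}$, let $\Phi_{W,\tau}$ be the vector whose
coordinate at $(x,\tau)$ is the square root of the weight of $x\in[q]^W$, and
whose other coordinates vanish. Let $E_W$ be the orthogonal projection onto the
span of these vectors as $\tau$ varies. Put
\[
Q_v=1-E_{\{v\}},\qquad H_W=\sum_{v\in W}Q_v .
\]
The projection $Q_v$ acts on $B_1(v)$ and changes only the spin at $v$. So
$Q_u$ and $Q_v$ commute unless $u$ and $v$ are adjacent.

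Call $v$ \emph{bad} in a configuration if a factor involving $v$ vanishes. Then
$Q_v$ fixes the corresponding basis vector. The off-diagonal entries of $Q_v$
join configurations in which $v$ is not bad, and these have the same bad
vertices. Hence $H_W$ is block diagonal, with blocks indexed by $\tau$, by the
set $B\subseteq W$ of bad vertices, and by $x_B$. Write the vectors of a block
as $f\cdot\Phi_{W\setminus B,(\tau,x_B)}$. Then the quadratic form of $H_W$ is
$|B|\norm{f}^2$ plus the right side of \eqref{eq:gap} for
$\mu_{W\setminus B,(\tau,x_B)}$, up to normalization. Thus $\ker H_W$ is the
range of $E_W$, and $H_W\ge\gamma(1-E_W)$.

\begin{lemma}\label{lem:surgery}
Suppose that $(W,\tau)$ and $(W',\tau')$ agree outside a set $B$. There is an
operator $\Lambda$ on $B_2(B)$ with $\Lambda\Phi_{W,\tau}=\Phi_{W',\tau'}$ and
$\norm{\Lambda}\le C^{|B|}$. It depends only on the data in $B_2(B)$, and
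$Z_{W',\tau'}/Z_{W,\tau}$ lies between $C^{-|B|}$ and $C^{|B|}$.
\end{lemma}
\begin{proof}
Fix the spins $y$ outside $B_1(B)$. The two vectors become a common scalar
times vectors $\varphi_y$ and $\varphi'_y$ on $B_1(B)$, which depend on $y$
only through $B_2(B)$. By permissiveness their norms lie between $C^{-|B|}$ and
$C^{|B|}$. Given $y$, let $\Lambda$ act as
$\ket{\varphi'_y}\bra{\varphi_y}/\norm{\varphi_y}^2$.
\end{proof}

We also give each vertex a qubit called its \emph{flag}, and we write $\cH$ for
the space of all spins and flags. Put
$\bar Q_v=1-E_{\{v\}}\otimes\ket0\bra0_v$ and $\bH_W=\sum_{v\in W}\bar Q_v$.
When the flagged subset of $W$ is $F$, we have $\bH_W=|F|+H_{W\setminus F}$.
So $\bH_W\ge\gamma(1-\bar E_W)$, where $\bar E_W$ projects onto the unflagged
part of $\ker H_W$. The kernel of $\bH=\bH_V$ is spanned by the unflagged unit
vector $\Omega=\Phi_V/\sqrt Z$.

\subsection{Local estimates}
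An operator $A$ is \emph{local for $W$}, with center $v$, if it has bounded
norm, acts on a ball $B_r(v)$ of bounded radius, and satisfies
$A\bar E_{W\cap B_r(v)}=0$. In that case
$A^*A\le C\bH_{W\cap B_r(v)}$. For a family with $O(1)$ members at each center,
it follows that
\begin{equation}\label{eq:local}
\textstyle\sum A^*A\le C\bH_W .
\end{equation}
The sum $O$ of such a family of Hermitian operators is called a
\emph{$W$-form}, and it satisfies $\pm O\le C\bH_W$. We use the same terms for
operators on spins alone, with $E$ and $H$ in place of $\bar E$ and $\bH$.

We need the detectability lemma, in the form proved by Anshu, Arad and
Vidick~\cite{AAV}. If $P_0$ is the product of the projections $1-Q_v$, $v\in U$,
in any order, then
\begin{equation}\label{eq:DL}
\ip{P_0\varphi}{H_UP_0\varphi}\le\Delta^2\bigl(\norm{\varphi}^2-\norm{P_0\varphi}^2\bigr).
\end{equation}
In particular $0\le P_0^*P_0-E_U\le\alpha(1-E_U)$, where
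$\alpha=\Delta^2/(\Delta^2+\gamma)$.

In the next lemma each vertex may carry $O(1)$ further qubits, and $H$ is $\bH$
plus the number of these qubits in state $1$. Forms are defined with respect to
$H$.

\begin{lemma}\label{lem:mono}
Let $O$ and $O'$ be forms with $O'-O\ge cH$. There is a constant $s_0>0$ such
that $e^{sO}\le e^{sO'}$ for $0\le s\le s_0$. For small enough $s$ we also have
$\norm{e^{s\bH}Ae^{-s\bH}}\le2\norm A$ for every operator $A$ on one vertex.
\end{lemma}
\begin{proof}
Put $D=O'-O$ and $O_t=O+tD$, for $t\in[0,1]$. Expand
$\mathrm{ad}_{O_t}^k(D)$ into nested commutators of local terms. At most
$C^kk!$ nonzero ones start from any given term of $D$. Each has norm at most
$C^{k+1}$. Each is also annihilated, on both sides, by the projection onto
$\ker H_X$, for some set $X$ within distance $C(k+1)$ of the starting term. Since
$H_X$ has gap $\gamma$, we get
$|\ip{\psi}{\mathrm{ad}_{O_t}^k(D)\psi}|\le C^{k}k!\ip{\psi}{H\psi}$ for
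$k\ge1$. Now
\[
\frac{d}{dt}e^{sO_t}=s\,e^{sO_t/2}\Bigl(\int_{-1/2}^{1/2}e^{szO_t}De^{-szO_t}\,dz\Bigr)e^{sO_t/2}.
\]
The integral is Hermitian and at least $D-CsH$, which is positive semidefinite
for small $s$. This proves the first claim. The same expansion gives
$\norm{\mathrm{ad}_{\bH}^k(A)}\le C^kk!\norm A$, and the second claim follows.
\end{proof}

\section{A spectral gap implies local cooling}\label{sec:cool}
Given \emph{jump operators} $J_g$, write
\[
\cL(O)=\sum_g\bigl(J_g^*OJ_g-\re(J_g^*J_gO)\bigr)=\sum_g\re\bigl(J_g^*[O,J_g]\bigr).
\]
This is a Lindblad generator. That is, every density matrix has an evolution
through density matrices along which $\frac{d}{dt}\langle O\rangle=\langle\cL(O)\rangle$
for all $O$.

\begin{theorem}\label{thm:cool}
There are jump operators, $O(1)$ at each center and all local for $V$, and a
$V$-form $\Psi$, such that $c\bH\le\Psi\le C\bH$ and $\cL(\Psi)\le-c\Psi$. Each
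jump operator depends only on the system within bounded distance of its center.
\end{theorem}

\subsection{The induction hypothesis}
Fix a proper $(\Delta+1)$-coloring of $G$. For $U\subseteq V$, a \emph{sweep}
runs through $U$ one color class at a time, and then again in reverse order.
Let $P_U$ be the product of the projections $1-Q_z$ along a sweep. Let
$\Theta_U$ be the composition, in the same order, of the maps
$A\mapsto Q_zAQ_z+(1-Q_z)A(1-Q_z)$. Then
\begin{equation}\label{eq:theta}
\Theta_U^t(A)\psi=P_U^tA\psi\quad\text{for }\psi\in\ker H_U,
\qquad 0\le P_U-E_U\le\alpha(1-E_U).
\end{equation}
Put $R(t)=4(\Delta+1)t+2$. The operator $\Theta_U^t(Q_u)$ lies between $0$ and
$1$, and it is local for $U\cup\{u\}$. Only the maps with
$B_1(z)\subseteq B_{R(t)-1}(u)$ affect it. Suppose that $d(u,w)>R(t)$. Then
$Q_w$ commutes with $\Theta_U^t(Q_u)$. Moreover, for $\psi\in\ker H_U$, both
$\psi$ and $Q_w\psi$ are annihilated by all the relevant $Q_z$. Hence
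\begin{equation}\label{eq:far}
\ip{P_U^tQ_u\psi}{Q_w\psi}=\ip{Q_u\psi}{Q_w\psi}\ge0
\qquad(d(u,w)>R(t),\ \psi\in\ker H_U).
\end{equation}

Fix $t_0$ with $\Delta\alpha^{t_0}/\gamma\le\gamma/2$. Partition $V$ into a
bounded number of classes $S_1,S_2,\dots$, such that vertices in the same class
are at distance more than $R(t_0)$. Each class $S_j$ will receive a rate
$r_j>0$, a weight $\omega_j>0$ and an integer $T_j\ge t_0$. We write
$r_u,\omega_u,T_u$ for the values belonging to the class of $u$. For
$u\in W\cap S_j$, put
\[
F_u^W=\Theta_{W\cap S_{<j}}^{T_j}(Q_u).
\]

\begin{lemma}\label{lem:knabe}
For every $i$ there are constants $r_j,\omega_j,T_j$ \textup{(}$j\le
i$\textup{)} and $c>0$ such that, for all $W\subseteq S_{\le i}$,
\begin{equation}\label{eq:knabe}
\sum_{\substack{u,w\in W\\ d(u,w)\le R(T_u)}}r_u\omega_w\re\bigl(F_u^WQ_w\bigr)\ \ge\ cH_W .
\end{equation}
\end{lemma}

We prove this by induction on $i$, the case $i=0$ being empty. We first draw two
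consequences from the statement for a given $i$. In both, $U\subseteq S_{\le i}$,
and only vertices of $U$ carry flags.

\begin{consequence}\label{con:cool}
Theorem~\ref{thm:cool} holds with $U$ and $\bH_U$ in place of $V$ and $\bH$.
\end{consequence}
\begin{proof}
Let $W$ be the set of unflagged vertices of $U$. For a small constant $\kappa$,
define
\[
\Psi=\sum_{w\in W}\omega_wQ_w+\kappa|U\setminus W| .
\]
Each jump operator below includes the projection onto one pattern of flags near
its center. So $\cL(\Psi)$ preserves the flags, and we may compute it for a
fixed $W$.

A \emph{freezing} jump at $u\in W$ applies $(r_uF_u^W)^{1/2}$ to the spins and
flags all of $W\cap B_{R(T_u)}(u)$. The terms of $\Psi$ outside this ball commute
with it. The terms $\omega_wQ_w$ inside the ball are absent after the jump. So
the freezing jumps contribute at most $C\kappa\sum_uF_u^W$ minus the left side
of \eqref{eq:knabe}. By \eqref{eq:local}, this is at most $-cH_W$ once $\kappa$
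is small.

A \emph{releasing} jump at $u\in U\setminus W$ is indexed by a spin $a$. It
projects onto $x_u=a$, removes the flag at $u$, and applies $\sqrt p\,\Lambda_a$.
Here $p$ is a small constant, and $\Lambda_a$ is the operator of
Lemma~\ref{lem:surgery} that frees $u$, controlled by the other fixed spins in
$B_2(u)$. The releasing jumps at $u$ contribute $pD_u$, where $D_u$ has bounded
norm and involves only the terms of $\Psi$ centered in $B_3(u)$. Put
$X=W\cap B_3(u)$. The operator $\Lambda_a$ maps the part of $\ker H_X$ with
$x_u=a$ into $\ker H_{X\cup\{u\}}$, and it changes norms there by a bounded
factor. Therefore $E_XD_uE_X\le-c\kappa E_X$. Bounding the off-diagonal blocks
by Cauchy--Schwarz gives
\[
D_u\le-c\kappa/2+C(1-E_X)\le-c\kappa/2+CH_X .
\]
For small $p$, the total contribution of all jumps is at most
$-cH_W-c|U\setminus W|$.
\end{proof}

The second consequence extends an inequality from $\ker H_U$ to all vectors.

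\begin{consequence}\label{con:transfer}
Let $S$ be disjoint from $U$, and let $O$ be a $(U\cup S)$-form on the spins
with $\ip{\psi}{O\psi}\ge0$ for all $\psi\in\ker H_U$. For every $\eta>0$ we
have $O\ge-\eta H_S-C_\eta H_U$. The constant $C_\eta$ may depend on the range
and norm of the terms of $O$.
\end{consequence}
\begin{proof}
Start from an unflagged unit vector and run the evolution of
Consequence~\ref{con:cool}. Let $v(t),z(t),o(t)$ be the expectations of
$\Psi,H_S,O$, so that $v(t)\le v(0)e^{-ct}$. The operators $J_g$ are local for
$U$, and the commutators $[O,J_g]$ and $[H_S,J_g]$ are local for $U\cup S$.
Cauchy--Schwarz and \eqref{eq:local} give
\[
|z'|+|o'|\le C\sqrt{v\,(v+z)} .
\]
Integrating the bound on $z'$ shows that $v(0)+z(t)\le C(v(0)+z(0))$. Hence
$|o(t)-o(0)|\le C\sqrt{v(0)(v(0)+z(0))}$ for all $t$. Every limit point of the
evolution is supported on $\ker H_U$, so $\liminf o(t)\ge0$. The claim follows
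because $v(0)\le C\langle H_U\rangle$.
\end{proof}

\subsection{Inductive proof of Lemma~\ref{lem:knabe}}
Assume the lemma for $i$. Write $W=U\cup S$, with $U\subseteq S_{\le i}$ and
$S\subseteq S_{i+1}$. Multiply all the old rates by $r$ and all the old weights
by $\omega$. Give the new class rate $1$, weight $1$ and parameter $T$. The
constants $r,\omega,T$ are chosen at the end. For $u\in S$ write $F_u=F_u^W$,
and put $P=P_U$. Define the $W$-forms
\[
\mathcal A=\sum_{\substack{u,w\in S\\ d(u,w)\le R(T)}}\re(F_uQ_w),\qquad
\mathcal B=\sum_{w\in U}G_wQ_wG_w,\quad\text{where }
G_w=\sum_{u\in S\cap B_{R(T)}(w)}F_u .
\]
For a vector $\psi$, put $h_U=\ip{\psi}{H_U\psi}$ and
$h_S=\ip{\psi}{H_S\psi}$.

We first estimate both forms when $\psi\in\ker H_U$. Let $\xi=H_S\psi$. For
$w\in U$, the vector $Q_w\xi$ equals $Q_wQ_u\psi$ if $w$ has a neighbor
$u\in S$ (necessarily unique), and it is zero otherwise. So
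\begin{equation}\label{eq:xi}
\norm{(1-E_U)\xi}^2\le\gamma^{-1}\ip{\xi}{H_U\xi}\le\Delta h_S/\gamma .
\end{equation}
If $d(u,w)>R(T)$, then $Q_wF_u\psi=0$. Thus $Q_wG_w\psi=Q_wP^T\xi$ by
\eqref{eq:theta}. Now \eqref{eq:DL} and \eqref{eq:xi} give
\[
\ip{\psi}{\mathcal B\psi}=\ip{P^T\xi}{H_UP^T\xi}\le\eta_Th_S,\qquad
\eta_T=\Delta^3\alpha^{2T-2}/\gamma .
\]

For $\mathcal A$ we replace $P^T$ by $P^{t_0}$. By \eqref{eq:far}, pairs at
distance more than $R(T)$ contribute nothing to the difference. The difference
may therefore be summed over all pairs:
\[
\ip{\psi}{\mathcal A\psi}=\sum_{\substack{u,w\in S\\ d(u,w)\le R(T)}}
\re\ip{P^{t_0}Q_u\psi}{Q_w\psi}+\ip{(P^T-P^{t_0})\xi}{\xi}.
\]
The last term is at least $-\gamma h_S/2$, by \eqref{eq:xi} and the choice of
$t_0$. The terms with $u\ne w$ are nonnegative by \eqref{eq:far}. A term with
$u=w$ is at least $\norm{E_UQ_u\psi}^2$. On $\ker H_U$, the operator $E_UQ_uE_U$
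is the compression of $H_{U\cup\{u\}}$. Its nonzero eigenvalues are thus at
least $\gamma$, and so $\norm{E_UQ_u\psi}^2\ge\gamma\norm{Q_u\psi}^2$. Hence
$\ip{\psi}{\mathcal A\psi}\ge\gamma h_S/2$.

Consequence~\ref{con:transfer} now gives, on the whole space,
\[
\mathcal A\ge\tfrac\gamma4H_S-C_TH_U,\qquad \mathcal B\le2\eta_TH_S+C_TH_U .
\]
Let $\psi$ be arbitrary, and split the left side of \eqref{eq:knabe} according
to whether $u$ and $w$ lie in $U$ or in $S$. Use the induction hypothesis for
the pairs in $U\times U$, and Cauchy--Schwarz for the mixed pairs. The
expectation is then at least
\[
r\omega c\,h_U-rC_1\sqrt{h_Uh_S}-\omega C_1\sqrt{h_U(2\eta_Th_S+C_Th_U)}
+\tfrac\gamma4h_S-C_Th_U ,
\]
where $c$ and $C_1$ do not depend on $r,\omega,T$. This is at least
\[
\tfrac\gamma8h_S+\Bigl(r\omega c-\frac{4r^2C_1^2}{\gamma}-\frac{8\omega^2C_1^2\eta_T}{\gamma}
-\omega C_1\sqrt{C_T}-C_T\Bigr)h_U .
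\]
First fix the ratio $\omega/r$ so that the first subtracted term is at most
$r\omega c/4$. Next choose $T$ so that the same holds for the second. Finally
choose $r$ so that it holds for the sum of the last two. This completes the
induction. Theorem~\ref{thm:cool} is now Consequence~\ref{con:cool} with $U=V$.
\qed

\subsection{The cooling circuit}
Let $\nu$ be a small constant. To each jump operator $J=J_g$ we associate a
\emph{gate}
\[
\begin{pmatrix}(1-\nu J^*J)^{1/2}&\sqrt\nu\,J^*\\ \sqrt\nu\,J&-(1-\nu JJ^*)^{1/2}\end{pmatrix}.
\]
It acts on $\cH$ and on a fresh qubit, its \emph{ancilla}, which starts in state
$0$. A gate is a \emph{reflection}, meaning a Hermitian unitary, and it fixes
$\Omega\otimes\ket0$. If the ancilla ends in state $1$, we say that the gate
\emph{jumps}. Its no-jump operator $(1-\nu J^*J)^{1/2}$ is Hermitian and has a
bounded inverse.

Divide the gates into $O(1)$ groups, each consisting of gates with disjoint
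supports. A \emph{layer} applies the groups in order and then in reverse order,
with a fresh ancilla for every application. A \emph{standard step} consists of
$m$ layers. A \emph{step} is a standard step, possibly followed by an initial
segment of another one. For a step, let $\sU$ be its unitary, and write
\[
\sS\psi=\sU(\psi\otimes\ket0)=\sum_hK_h\psi\otimes\ket h .
\]
Here $h$ ranges over \emph{histories}, which are sets of gates that jump. For a
standard step, $K=K_\emptyset$ is Hermitian and $K\Omega=\Omega$. We write
$\norm{\psi}_s=\norm{e^{s\bH}\psi}$.

\begin{proposition}\label{prop:step}
For every $\theta\in(0,1/2]$ there are constants $m,s_0,c$ such that every step
satisfies $\sS^*\bH\sS\le\theta\bH$ and
\begin{equation}\label{eq:step}
\sum_he^{cs|h|}\norm{K_h\psi}_s^2\le\norm{\psi}_{\theta s}^2\qquad(0\le s\le s_0).
\end{equation}
\end{proposition}
\begin{proof}
Each term of $\Psi$ is affected by only $O(1)$ gates of a layer. So a layer
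transforms $\Psi$ into $\Psi+2\nu\cL(\Psi)$ plus $\nu^2$ times a form. For small
$\nu$ this is at most $(1-c\nu)\Psi$. An initial segment of a layer transforms
$\Psi$ into a form, which is at most $C\Psi$. For large $m$ we conclude that
$\sS^*\bH\sS\le(\theta/8)\bH$.

Let $N$ count the ancillas in state $1$. Since $\sS^*N\sS$ is a form, there is a
constant $\beta>0$ with $\sS^*(\bH+\beta N)\sS\le(\theta/4)\bH$. The operator
$O=\sU^*(\bH+\beta N)\sU$ is a form for $\bH+N$, and each of its terms $O_v$ is
positive semidefinite. Let $\pi_v$ project the ancillas on which $O_v$ acts onto
state $0$. Then $O_v\le2\pi_vO_v\pi_v+C(1-\pi_v)$. Summing over the terms gives
$O\le(\theta/2)\bH+CN$. By Lemma~\ref{lem:mono},
$e^{2sO}\le e^{2s(\theta\bH+(C+1)N)}$ for small $s$. Compressing both sides to
the ancilla state $\ket0$ yields \eqref{eq:step}.
\end{proof}

\section{Approximation by vectors of low degree}\label{sec:degree}
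Let $\cV_k\subseteq\cH$ be the span of the vectors $A\Omega$, where $A$ acts on
at most $k$ vertices. Let $\Pi_{\ge k}$ be the projection onto
$\cV_{k-1}^\perp$, with $\Pi_{\ge0}=1$. We show that vectors of low energy are
exponentially close to $\cV_k$. The starting point is a strengthening of
\eqref{eq:gap}.

\begin{lemma}\label{lem:jackson}
If $f\in L^2(\mu_{W,\tau})$ is orthogonal to every function of at most $k$
spins, then the right side of \eqref{eq:gap} is at least $c(k+1)\norm f^2$.
\end{lemma}
\begin{proof}
Assume $f\ne0$. For $A\subseteq W$, put $f_A=\E[f\mid x_A]$, and for
$u\notin A$ put $\partial_u^A=f_{A\cup u}-f_A$. Let $A$ contain each vertex
independently with probability $p$, and set $F(p)=\E_A\norm{f_A}^2$. Then
\[
pF'=\E_A\sum_{u\in A}\norm{\partial_u^{A\setminus u}}^2,\qquad
(1-p)F'=\E_A\sum_{u\notin A}\norm{\partial_u^A}^2 .
\]
Let $Y_A=\sum_{u\in A}\partial_u^{A\setminus u}$, so that
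$\E_A\ip{Y_A}{f_A}=pF'$. For distinct $u,w\notin A$,
\[
\ip{\partial_u^{A\cup w}}{\partial_w^{A\cup u}}
=\norm{f_{A\cup u\cup w}}^2-\norm{f_{A\cup u}}^2-\norm{f_{A\cup w}}^2+\norm{f_A}^2
+\ip{\partial_u^A}{\partial_w^A}.
\]
Cauchy--Schwarz therefore gives
\begin{equation}\label{eq:AL}
(pF')^2\le F\cdot\bigl(pF'+p^2F''+p^2X\bigr),\qquad
X=(1-p)^{-2}\,\E_A\sum_{\substack{u,w\notin A\\ u\ne w}}\ip{\partial_u^A}{\partial_w^A}.
\end{equation}

We claim that $X\le CF'$ for all $p\in(0,1)$. Given $x_A$, the function
$\partial_u^A$ depends only on $x_u$ and has mean zero. So \eqref{eq:gap} gives
$\norm{\sum_u\partial_u^A}^2\le\gamma^{-1}\sum_u\norm{\partial_u^A}^2$, and
hence $X\le F'/(\gamma(1-p))$. This proves the claim for $p$ bounded away from
$1$.

For $p$ near $1$, note that only pairs in the same component $B$ of
$G[W\setminus A]$ contribute to $X$. By \eqref{eq:gap} on $B$, such a component
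contributes at most
\[
|B|^2\norm{f_{A\cup B}-f_A}^2\le\gamma^{-1}|B|^2\sum_{z\in B}\norm{\partial_z^{(A\cup B)\setminus z}}^2 .
\]
The probability of $A$ is $((1-p)/p)^{|B|}$ times that of $A\cup B$. At most
$(e\Delta)^j$ connected sets of size $j$ contain a given $z$. Hence
\[
X\le\gamma^{-1}pF'\sum_{j\ge2}j^2(e\Delta)^j(1-p)^{j-2}p^{-j}\le CF'
\]
for $p$ near $1$, and the claim follows.

With $g=pF'/F$, inequality \eqref{eq:AL} now implies $g'\ge-Cg$. Since $f_A=0$
whenever $|A|\le k$, we have $g(0+)\ge k+1$. So $g(1)\ge e^{-C}(k+1)$. Finally,
$F(1)=\norm f^2$, and $F'(1)$ is the right side of \eqref{eq:gap}.
\end{proof}

\begin{lemma}\label{lem:band}
We have $\bH\cV_k\subseteq\cV_{k+\Delta+1}$. Moreover,
$\norm{\bH\varphi}\le Ck\norm\varphi$ for $\varphi\in\cV_k$, and
$\ip{\varphi}{\bH\varphi}\ge ck\norm\varphi^2$ for $\varphi\perp\cV_{k-1}$.
\end{lemma}
\begin{proof}
The vector $\bar Q_vA\Omega$ vanishes unless $B_1(v)$ meets the support of $A$.
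This proves the first claim. Write $\bH$ as a sum of $O(1)$ operators, each a
sum of projections with disjoint supports. For each of these operators, $\cV_k$
lies in the span of the eigenvectors with eigenvalue at most $k$. This proves
the second claim.

For the third, decompose $\varphi$ into the blocks of Section~\ref{sec:prelim}.
Consider a block in which $B$ is the set of flagged or bad vertices. By
Lemma~\ref{lem:surgery}, a function of $j$ spins times
$\Phi_{V\setminus B,x_B}$, with the flags of the block, lies in
$\cV_{j+C|B|}$. By Lemma~\ref{lem:jackson}, the energy of the component of
$\varphi$ in this block is at least $|B|+c\max(0,k-C|B|)$ times its squared
norm. This factor is at least a constant times $k$.
\end{proof}

\begin{lemma}\label{lem:weighted}
There is a constant $\theta_0\in(0,1/2]$ such that, for all small $s>0$ and all
$k\ge0$,
\[
\norm{\Pi_{\ge k}\psi}_{\theta_0s}\le Ce^{-csk}\norm\psi_s .
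\]
\end{lemma}
\begin{proof}
Let $k\ge2$; the remaining cases follow from $\Pi_{\ge1}=1-\ket\Omega\bra\Omega$.
Let $N$ be the operator equal to $j$ on $\cV_j\cap\cV_{j-1}^\perp$. For a small
constant $\beta$, put $w=e^{\beta\min(N,k)}$ and $R=\Pi_{\ge\lfloor k/2\rfloor}$.
By Lemma~\ref{lem:band}, $\bH$ is banded with respect to $N$, and
$\norm{w\bH w^{-1}-\bH}\le C\beta k$. So on the range of $R$, the operator
$A=Rw\bH w^{-1}R$ satisfies $\re A\ge2c_1k$ for some constant $c_1>0$.

Let $P$ be the spectral projection of $\bH$ onto $[0,c_1k]$, and put $X=wRP$.
Then
\[
AX-X\bH P=-wR\bH(1-R)P .
\]
The left side has norm at least $c_1k\norm X$. By Lemma~\ref{lem:band}, the
right side has norm at most $Cke^{\beta k/2}$. Hence
$\norm{\Pi_{\ge k}P}\le e^{-\beta k}\norm X\le Ce^{-\beta k/2}$. Writing
$\psi=P\psi+(1-P)\psi$, we obtain, for small $s$,
\begin{equation}\label{eq:tail}
\norm{\Pi_{\ge k}\psi}\le Ce^{-c_1sk}\norm\psi_s .
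\end{equation}

For $\varphi\in\cV_k$, Lemma~\ref{lem:band} gives
$\norm{\bH^j\varphi}\le C^jk(k+1)\cdots(k+j-1)\norm\varphi$. So
$\norm\varphi_s\le e^{Csk}\norm\varphi$ for small $s$. Applying this to
$\varphi=\psi-\Pi_{\ge k}\psi$ shows that
$\norm{\Pi_{\ge k}\psi}_{2\theta_0s}\le2e^{2C\theta_0sk}\norm\psi_s$. Combine
this with \eqref{eq:tail}, using
$\norm{\xi}_{\theta_0s}^2\le\norm\xi\,\norm\xi_{2\theta_0s}$, and take
$\theta_0$ small.
\end{proof}

\section{Histories of the cooling circuit}\label{sec:hist}
From now on we use the steps of Proposition~\ref{prop:step} with
$\theta=\theta_0$, and we fix a small $s>0$. There is a constant $r$ with the
following properties. First, if $A$ acts on $X\subseteq V$, then $\sU A\sU^*$
acts on $B_r(X)$ and on the ancillas of gates centered there. Second,
\begin{equation}\label{eq:cone}
\begin{gathered}
K_hA\Omega=A'\Omega\ \text{ for some $A'$ acting on $B_r(X)$},\\
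K_hA\Omega=0\ \text{ if $h$ contains a gate centered outside $B_r(X)$.}
\end{gathered}
\end{equation}
Indeed, a gate that is disjoint from the current support acts directly on
$\Omega$, which it fixes without jumping.

A gate centered at $v$ in step $j$ is placed at the point $(v,j)$ of the product
graph $G\times\mathbb Z$.

\begin{definition}[\textbf{Size}]
The \emph{size} of a set of points of $G\times\mathbb Z$ is the minimum of
$\sum_i(|Z_i|+\ell)$ over all covers of the set by connected sets $Z_i$. The
size of a history is the size of the set of its points.
\end{definition}

Size is subadditive, and it does not increase on passing to a subset. For at
most $n$ steps, there are $e^{O(D)}$ histories of size at most $D$, and they can
be listed in time $n^{O(1)}e^{O(D)}$. To see this, note that each $Z_i$ can be
chosen in at most $n^2C^{|Z_i|}\le C^{|Z_i|+\ell}$ ways, and that each point
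carries $O(1)$ gates.

\begin{lemma}\label{lem:hist}
Apply $t$ steps to an arbitrary unit vector. Between steps, insert single-vertex
contractions at a set $\Gamma$ of points, where the one at $(v,j)$ follows step
$j$. Consider the part of the output in which the jumps after step $2\ell$ form
a history of size more than $D$. Its squared norm is at most
$C^{t+\size(\Gamma)}e^{-cD}$.
\end{lemma}
\begin{proof}
Fix a history $h$. List the points of its jumps after step $2\ell$ in order of
time, as $(v_i,t_i)$. Use the metric $\max(d(v,v')/r,|j-j'|)$ on points. Let
$d_i$ be the distance from the $i$-th point to the union of $\Gamma$ and the
earlier points of the list, and put $e_i=\min(\ell,\lfloor d_i/3\rfloor)$. If
$e_i<\ell$, join the point to its nearest predecessor by a path. Otherwise start
a new connected set. This shows that the listed points have size at most
\begin{equation}\label{eq:sizebound}
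\size(\Gamma)+C\sum_i(1+e_i).
\end{equation}

Call $i$ \emph{active} at time $j$ if $t_i-e_i\le j<t_i$. Let $n_j$ be the number
of indices active at time $j$. Then $\sum_jn_j=\sum_ie_i$, and $n_j=0$ for
$j\le\ell$. If $i$ is active at time $j$, then the backward cone
\[
\{(v,j'):j\le j'\le t_i,\ d(v,v_i)\le r(t_i-j')\}
\]
contains no point of $\Gamma$. The bases $B_{r(t_i-j)}(v_i)$ of these cones are
pairwise disjoint. Indeed, if the bases for $i<i'$ met, we would have
$d_{i'}\le2e_{i'}<d_{i'}$.

Let $K_{>j}$ be the operator that $h$ applies after step $j$, including the
insertions. If $A$ acts on fewer than $n_j$ vertices, then it misses one of the
bases, and \eqref{eq:cone} gives $K_{>j}A\Omega=0$. Therefore
$K_{>j}=K_{>j}\Pi_{\ge n_j}$. Applying this identity for each $j$ in increasing
order, we may insert $\Pi_{\ge n_j}$ after step $j$ for all $j$ at once.

Now fix the sequence $(n_j)$. Insert these projections, and then enlarge the sum
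over histories with this sequence to a sum over all histories. After time
$\ell$ we alternate between two bounds. Lemma~\ref{lem:weighted} passes from
$\norm\cdot_s$ to $\norm\cdot_{\theta_0s}$ and gains a factor $Ce^{-csn_j}$.
Inequality \eqref{eq:step} passes back, with a weight exponential in the number
of jumps. Each insertion costs a factor $2$, by Lemma~\ref{lem:mono}. For the
first $\ell$ steps we use \eqref{eq:step} alone, which multiplies the exponent
by $\theta_0\le1/2$ at each step going backward. The norm that remains on the
input is at most $e^{s2^{-\ell}n}\le e^s$. Thus, for a constant $c'>0$,
\[
\sum_{h\text{ with sequence }(n_j)}e^{c'\#\{i\}}\norm{K_{h}\psi}^2\le C^{t+|\Gamma|}e^{-2c'\sum_jn_j},
\]
where $K_h$ now denotes the whole evolution and $\#\{i\}$ is the number of
listed points. Multiply by $e^{c'\sum_jn_j}$ and sum over all sequences, which
costs a further factor $C^t$. The lemma follows from \eqref{eq:sizebound},
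Markov's inequality, and $|\Gamma|\le\size(\Gamma)$.
\end{proof}

For inputs generated from $\Omega$ there is no need to discard the first $2\ell$
steps. A \emph{modified vector} with parameters $(t,\Gamma)$ is obtained as
follows. Take an initial segment of the no-jump operators of $t$ standard steps.
At each point of $\Gamma$, replace or add $O(1)$ factors, using arbitrary
contractions that act within bounded distance of the point. Apply the result to
$\Omega$.

\begin{lemma}\label{lem:modified}
Apply $t'$ steps to a modified vector with parameters $(t,\Gamma)$, with
insertions at a set $\Gamma'$ as in Lemma~\ref{lem:hist}. The part of the output
whose history has size more than $D$ has squared norm at most
$C^{\ell+t+t'+\size(\Gamma)+\size(\Gamma')}e^{-cD}$.
\end{lemma}
\begin{proof}
Prefix $2\ell$ no-jump steps, which fix $\Omega$, and merge an incomplete last
step with the step before it. The no-jump operators have bounded inverses, and
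a step has bounded depth. So each modification can be conjugated to the end of
its step, where it becomes a bounded operator on a ball of bounded radius.
Expand these operators into products of single-vertex contractions. The total
coefficient is at most $C^{|\Gamma|}$, and the insertions lie in a set of size
$O(\size(\Gamma))$. Each term is the part of an evolution as in
Lemma~\ref{lem:hist} in which the initial steps have no jumps, so that lemma
applies.
\end{proof}

\section{The algorithm}\label{sec:alg}
By adding isolated vertices with one allowed spin, we may assume that $n$
exceeds $4/\varepsilon$ and any given constant. Order the vertices as
$v_1,\dots,v_n$. Let \emph{system $i$} be the spin system on $v_1,\dots,v_i$
obtained by fixing all other spins to $1$, and let $Z_i$ be its partition
function. Thus $Z_0=1$ and $Z_n=Z$. Each of these systems is permissive and has
uniform gap $\gamma$.

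We build their circuits with the same constants, using distances in $G$. We
index the gates in the same way for all $i$, taking $J_g=0$ where a gate is not
needed. Then the circuits of systems $i$ and $i+1$ differ only within bounded
distance of $v_{i+1}$.

Let $\delta=n^{-k}$, for a large constant $k$, and let $T=2\ell$. Choose
$T',d,D,D'$, in this order, to be constant multiples of $\ell$, each large
enough in terms of $k$ and its predecessors. \emph{In the error bounds below, the
constant $C$ does not depend on $k$.}

Fix $i$. Objects belonging to system $i+1$ will carry a prime. Let $\cY_D$ be
the set of histories of $T'$ standard steps that have size at most $D$. Let
$\sI_0$ be the isometry that applies these $T'$ steps. Let $\sP_0$ be the
projection onto
\[
\cE_0=\operatorname{span}\{\Omega\otimes\ket h:h\in\cY_D\},
\]
and let $\sP_-$ be the same projection with $d$ in place of $D$. A
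\emph{letter} is a Pauli matrix $X$ or $Z$ acting on one of the $O(n)$ qubits
of $\cH$. For each letter $a$, define the matrix of polynomial dimension
\[
M_a^\star=\sP_0\sI_0\,a\,\sI_0^*\sP_0 .
\]

\begin{proposition}\label{prop:update}
Suppose we are given Hermitian matrices $M_a$ with
$\norm{M_a-M_a^\star}\le\delta$ for all letters of system $i$. In polynomial
time we can compute such matrices for system $i+1$, and approximate
$Z_{i+1}/Z_i$ within a factor $1\pm\delta$.
\end{proposition}

System $0$ has no letters, so Theorem~\ref{thm:main} follows by $n$
applications of this proposition. The rest of the section proves it.

\subsection{The three stages}
Let $\mathbb F$ be the free unital algebra on the letters, and let $\pi$ be its
evaluation on $\cH$. The \emph{relators} are the elements $a^3-a$ and
$aa'\mp a'a$, with signs chosen so that they lie in $\ker\pi$. For a relator
$\rho$, let $\rho_M(Y)$ denote the derivative of $\rho$ at the tuple $M$ in the
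direction $Y$.

Let $L$ be a reflection on $O(1)$ qubits, some in $\cH$ and some auxiliary.
Expanding in Pauli matrices, choose a self-adjoint polynomial $p_L$ of bounded
degree with $\pi(p_L)=L$. Its coefficients are bounded operators on the
auxiliary qubits. Put
\[
f(x)=(3x-x^3)/2,\qquad \phi(x)=f\bigl(\max(-2,\min(2,x))\bigr),\qquad \hat p_L=f(p_L).
\]
Then $\pi(\hat p_L)=L$ and $|\phi|\le1$. For a tuple $M$ of Hermitian matrices,
we define the Hermitian contraction $M[L]=\phi(p_L(M))$.

\medskip\noindent\textbf{Stage 1: correction.}
Find Hermitian matrices $N_a$ on $\cE_0$ such that
\begin{equation}\label{eq:sdp}
\norm{N_a}\le2\delta,\qquad
\norm{\sP_-\bigl(\rho(M)+\rho_M(N)\bigr)\sP_-}\le C\delta^2\quad\text{for every relator }\rho .
\end{equation}
Set $M^{(0)}=M+N$.

\medskip\noindent\textbf{Stage 2: extension.}
For $0\le t<T$, put $\sI_{t+1}=(\sI_t\otimes1)\sS$, where $\sS$ is a standard
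step. Let $\cE_t$ be the tensor product of $\cE_0$ with the span of those
histories of the $t$ added steps that have size at most $D'$. Let $\sP_t$ be the
projection onto $\cE_t$. Matrices on $\cE_t$ are extended by zero. Compute
\[
M_a^{(t+1)}=\sP_{t+1}\,M^{(t)}[\sU a\sU^*]\,\sP_{t+1}.
\]
Note that $\sI_T\Omega$ is the basis vector of $\cE_T$ with no jumps.

\medskip\noindent\textbf{Stage 3: evaluation.}
By Lemma~\ref{lem:surgery}, there is a local contraction $\Lambda:\cH\to\cH'$
such that $\Lambda\Omega$ is a multiple of $\Omega'$. Its squared norm is a
known constant times $Z_{i+1}/Z_i$, and it is bounded below by a constant. Let
$\mathsf Y$ project the ancillas of $\sI_0'$ onto the span of $\cY_D$. For each
letter $a$ of system $i+1$, define
\[
X_0=K^{T'}\Lambda^*\Lambda K^{T'},\qquad
X_a=K^{T'}\Lambda^*\,\mathsf Y\,\sI_0'\,a\,\sI_0'^*\,\mathsf Y\,\Lambda K^{T'} .
\]
Then $\bra\Omega X_0\ket\Omega=\norm{\Lambda\Omega}^2$, and
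$\bra\Omega X_a\ket\Omega$ is $\norm{\Lambda\Omega}^2$ times the matrix
$M_a^\star$ of system $i+1$.

Call all qubits outside $\cH$ the \emph{register}; it includes the qubits of
$v_{i+1}$. Write each $X\in\{X_0,X_a\}$, gate by gate, as a product of at most
$n^2$ factors. Each factor is either a reflection on $O(1)$ qubits or a
contraction acting on the register alone. This is possible because every local
contraction is a block of a local reflection. In $\sI_0'$ we prepare each
ancilla just before its gate, and we apply $\mathsf Y$ after each gate. This
does not change the product, since $\cY_D$ is closed under subsets. We treat
$\sI_0'^*$ symmetrically.

Replace each reflection $L$ by $M^{(T)}[L]$, and take the expectation in
$\sI_T\Omega$. Call the result $\widetilde X$. Output the Hermitian part of
$\widetilde X_a/\widetilde X_0$ as the new $M_a$, and use $\widetilde X_0$ to
estimate $Z_{i+1}/Z_i$.

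\medskip
All the spaces $\cE_t$ have polynomial dimension. Each operator $M^{(t)}[L]$
involves only $\cE_t$ and $O(1)$ further qubits. Each entry of $\widetilde X$ is
a product of blocks of such operators. So Stages 2 and 3 take polynomial time.

\subsection{Truncation errors}
Let $C_0$ be a constant that bounds both the number of vertices in two balls of
radius $r$ and the number of vertices on which any reflection of Stage 3 acts.

\begin{definition}[\textbf{Probes}]
A \emph{probe} of depth $j$ is an operator $A_j\sS A_{j-1}\cdots\sS A_0$. Here
each $A_i$ is a product of letters on a set $V_i\subseteq V$, with
$|V_i|\le C_0$ and $V_{i+1}\subseteq B_r(V_i)$. A letter is \emph{on} the probe
if its vertex lies in $V_j$.
\end{definition}

The insertions of a probe of depth at most $T$ form a set of size $O(\ell)$. An
\emph{intermediate vector} is obtained from $\Omega\otimes\xi$ by applying an
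initial segment of the factors of some $X$ or of its adjoint. Here $\xi$ is any
unit vector in the span of $\cY_D$, and it is omitted for $X_0$. Operators act
as the identity on tensor factors where they are not defined.

\begin{lemma}\label{lem:trunc}
The constants $T',d,D,D'$ can be chosen so that
$\norm{K^{T'}-\ket\Omega\bra\Omega}\le\delta^2$ and the following hold.
\begin{enumerate}
\item $\norm{(1-\sP_-)\sI_0\sW}\le\delta^2$ for every probe $\sW$ of depth $T$.
\item $\norm{(1-\sP_0)\sI_0w\sI_0^*\sP_-}\le\delta^2$ for every product $w$ of
at most three letters.
\item $\norm{(1-\sP_t)\sI_t\sW\psi}\le2\delta^2$ for every probe $\sW$ of depth
$T-t$ and every intermediate vector $\psi$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $\sI_0^*\bH\sI_0\le n2^{-T'}$. So for large $T'$,
\begin{equation}\label{eq:cold}
\norm{(1-\ket\Omega\bra\Omega)\sI_0}\le\delta^2/2 .
\end{equation}
Since $K$ is Hermitian and fixes $\Omega$, this also gives the bound on
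$K^{T'}$. Item 1 follows from \eqref{eq:cold} and Lemma~\ref{lem:hist}, for
large $d$.

For $h\in\cY_d$, the vector $w\sI_0^*(\Omega\otimes\ket h)$ is a modified
vector with $t=T'$ and $\size(\Gamma)=O(d)$. Here we use that the gates of a
standard step appear in palindromic order. Apply Lemma~\ref{lem:modified}, and
sum over the $e^{O(d)}$ choices of $h$. Together with \eqref{eq:cold}, this
gives item 2 for large $D$.

For item 3, note that $\sI_t\sW$ is $\sI_0$ composed with a probe of depth $T$.
By item 1, it remains only to bound the size of the history of the $t$ added
steps. Expand $\psi$ according to the basis states of the register. For the
qubits of $v_{i+1}$, do this at every gate that touches them. We obtain
$e^{O(D)}$ terms, each with coefficient at most $1$. Each term is a modified
vector with at most $4T'$ steps. Its modifications lie at the points of two
histories from $\cY_D$, near $v_{i+1}$, and at $O(1)$ other points. So they have
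size $O(D)$, and Lemma~\ref{lem:modified} gives the claim for large $D'$.
\end{proof}

Item 2 shows that $\norm{\sP_-\rho(M^\star)\sP_-}\le C\delta^2$ for every
relator. So, for a suitable constant in \eqref{eq:sdp}, every Hermitian tuple
within distance $\delta^2$ of $M^\star-M$ is a solution. The constraints are
convex, and the ellipsoid method finds a solution in polynomial time. Put
$Y=M^{(0)}-M^\star$. Expanding $\rho(M^{(0)})$ about $M$ and about $M^\star$
gives
\begin{equation}\label{eq:tangent}
\norm{Y_a}\le3\delta,\qquad\norm{\sP_-\,\rho_{M^\star}(Y)\,\sP_-}\le C\delta^2 .
\end{equation}

\subsection{The first-order error}
Given operators $y(a)$ on $\cH$, extend $y$ linearly to $\mathbb F$ by
$y(1)=0$ and
\[
y(pp')=y(p)\pi(p')+\pi(p)y(p').
\]
If a polynomial has operator coefficients on auxiliary qubits, $y$ leaves the
coefficients unchanged. Define
\[
y_0(a)=\sI_0^*Y_a\sI_0,\qquad y_{t+1}(a)=\sS^*\,y_t(\hat p_{\sU a\sU^*})\,\sS .
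\]
No truncation appears in this recursion, which is used only in the analysis.

\begin{lemma}\label{lem:inner}
There is an operator $\Xi$ on $\cH$ with $\norm\Xi\le n^C\delta$ and
$\norm{y_T(a)-[\Xi,a]}\le n^C\delta^2$ for every letter $a$.
\end{lemma}
\begin{proof}
Clearly $\norm{y_T(a)}\le C^T\delta$. We first show that
$\norm{y_T(\rho)}\le C^T\delta^2$ for every relator $\rho$.

Since $(\sU a\sU^*)\sS=\sS a$, and likewise for adjoints, we have
$y_{t+1}(\rho)=\sS^*y_t(\tilde\rho)\sS$. Here $\tilde\rho$ is obtained from
$\rho$ by substituting $\hat p_{\sU a\sU^*}$ for each letter $a$. It has bounded
degree, it lies in $\ker\pi$, and its letters lie within distance $r$ of the
one or two letters of $\rho$. Monomials in normal order are linearly independent
under $\pi$. So sorting the letters expresses $\tilde\rho$ as a sum of $O(1)$
terms $B\otimes w\rho'w'$. In each term $B$ is a bounded operator on the
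ancillas, $w$ and $w'$ are monomials, and $\rho'$ is $a^2-1$ or $aa'\mp a'a$.
Moreover,
\[
y_t(w\rho'w')=\pi(w)y_t(\rho')\pi(w'),\qquad y_t(a^2-1)=y_t(a^3-a)\,a .
\]
Iterating, we find that $y_T(\rho)$ is a sum of at most $C^T$ terms
$\sW'^*(y_0(\rho')\otimes B)\sW$. Here $\norm B\le C^T$, the operators $\sW$ and
$\sW'$ are probes of depth $T$, and $\rho'$ is a relator whose letters are on
both probes.

By Lemma~\ref{lem:trunc}(1), we have
$M_a^\star\sI_0\sW=\sI_0a\sW+O(\delta^2)$ when $a$ is on $\sW$, and $a\sW$ is
again a probe. So, up to an error $O(\delta^2\norm B)$, each term equals
\[
\sW'^*\sI_0^*\bigl(\sP_-\rho'_{M^\star}(Y)\sP_-\otimes B\bigr)\sI_0\sW .
\]
By \eqref{eq:tangent}, this has norm $O(\delta^2\norm B)$, which proves the
bound on $y_T(\rho)$.

Now let $\Xi$ be the average of $y_T(w)\pi(w)^{-1}$ over all monomials $w$ in
normal order with no repeated letter. Then $\norm\Xi\le CnC^T\delta$. For a
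letter $a$, the product $aw$ reduces to $\pm w'$ by $O(n)$ relations, and
$w\mapsto w'$ is a bijection. Therefore
\[
y_T(w')\pi(w')^{-1}=y_T(a)\,a+a\,y_T(w)\pi(w)^{-1}a+O(nC^T\delta^2).
\]
Average over $w$ and multiply on the right by $a$. The result is
$y_T(a)=\Xi a-a\Xi+O(nC^T\delta^2)$, and $C^T=n^{O(1)}$.
\end{proof}

\subsection{The second-order error}
We use the following elementary expansion.

\begin{lemma}\label{lem:product}
Let $\sI$ be an isometry, let $L_1,\dots,L_m$ be contractions on its domain, and
let $M_1,\dots,M_m$ be operators of norm at most $\beta$ on its codomain, where
$\beta\ge1$. Put $\psi_j=L_j\cdots L_1\psi$ and
$\psi'_j=L_{j+1}^*\cdots L_m^*\psi'$. Suppose that for all $j$,
\[
\norm{(M_j\sI-\sI L_j)\psi_{j-1}}\le\lambda,\qquad
\norm{(M_j^*\sI-\sI L_j^*)\psi'_j}\le\lambda .
\]
Then $\norm{M_m\cdots M_1\sI\psi-\sI\psi_m}\le m\beta^m\lambda$, and
\[
\ip{\sI\psi'}{M_m\cdots M_1\sI\psi}=\ip{\psi'}{\psi_m}
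+\sum_j\ip{\psi'_j}{(\sI^*M_j\sI-L_j)\psi_{j-1}}+O(m^2\beta^m\lambda^2).
\]
\end{lemma}
\begin{proof}
The first claim follows from
\[
M_m\cdots M_1\sI\psi-\sI\psi_m=\sum_jM_m\cdots M_{j+1}(M_j\sI-\sI L_j)\psi_{j-1}.
\]
For the second, pair this identity with $\sI\psi'$, and apply the first claim to
$M_{j+1}^*\cdots M_m^*\sI\psi'$.
\end{proof}

A \emph{test vector at level $t$} is a vector $\sW\psi$, where $\sW$ is a probe
of depth $T-t$ and $\psi$ is an intermediate vector, followed by any contraction
on the register and the ancillas of $\sW$.

\begin{lemma}\label{lem:second}
Let $\xi,\xi'$ be test vectors at level $t$, and let $a$ be a letter on both of
their probes. Then
\begin{align}
\norm{(M_a^{(t)}\sI_t-\sI_ta)\xi}&\le C^{t+1}\delta,\label{eq:first}\\
\bigl|\ip{\xi'}{(\sI_t^*M_a^{(t)}\sI_t-a-y_t(a))\xi}\bigr|&\le C^{t+1}\delta^2 .\label{eq:second}
\end{align}
For $t=T$, the same bounds hold for each reflection $L$ of Stage~3 and
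intermediate vectors $\xi,\xi'$, with $M^{(T)}[L]$, $L$ and $y_T(\hat p_L)$ in
place of $M_a^{(T)}$, $a$ and $y_T(a)$, and with a larger constant $C$.
\end{lemma}
\begin{proof}
For $t=0$, both bounds follow from Lemma~\ref{lem:trunc}(1) and
$\norm{Y_a}\le3\delta$. Let $\lambda$ and $\zeta$ bound the left sides of
\eqref{eq:first} and \eqref{eq:second} at level $t$. Let $\xi,\xi'$ be test
vectors at level $t+1$, and put $L=\sU a\sU^*$ and $p=p_L(M^{(t)})$.

Any product of letters of $p_L$ applied to $\sS\xi$ or to $\sS\xi'$ is a test
vector at level $t$. Apply Lemma~\ref{lem:product}, with $\beta=2$, to each of
the $O(1)$ monomials of $\hat p_L$, absorbing its coefficient into the test
vector. Since $L\sS=\sS a$, we get
\[
f(p)\sI_{t+1}\xi=\sI_{t+1}a\xi+O(\lambda),\qquad
\ip{\sI_{t+1}\xi'}{f(p)\sI_{t+1}\xi}=\ip{\xi'}{(a+y_{t+1}(a))\xi}+O(\zeta+\lambda^2).
\]
Because $L^2=1$, the same argument gives
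$\norm{(p^2-1)\sI_{t+1}\xi}=O(\lambda)$, and likewise for $\xi'$.

We have $\norm p\le C$, and $\phi=f$ on $[-2,2]$. So
$\phi(p)-f(p)=(p^2-1)g(p)(p^2-1)$ for a bounded function $g$. Replacing $f$ by
$\phi$ therefore changes the first estimate by $O(\lambda)$ and the second by
$O(\lambda^2)$. By Lemma~\ref{lem:trunc}(3), inserting the projections
$\sP_{t+1}$ changes both by $O(\delta^2)$. Thus the errors at level $t+1$ are at
most $C(\lambda+\delta^2)$ and $C(\zeta+\lambda^2+\delta^2)$. Solving this
recurrence gives \eqref{eq:first} and \eqref{eq:second}. The last claim is the
same computation at level $T$, without $\sS$ and without the projections.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:update}]
Let $X$ be $X_0$ or $X_a$, and let $\xi,\xi'$ be unit vectors in the span of
$\cY_D$ (omitted for $X_0$). Apply Lemma~\ref{lem:product} to the factors of
$X$, with $\sI=\sI_T$ and $\beta=1$. Factors that act only on the register are
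applied exactly. For a reflection $L$, Lemmas~\ref{lem:second}
and~\ref{lem:inner} let us replace $\sI_T^*M^{(T)}[L]\sI_T-L$ by $[\Xi,L]$,
with error $n^C\delta^2$. Since $\Xi$ commutes with operators on the register,
these commutators add up to $[\Xi,X]$. Hence
\[
\norm{\widetilde X-\bra\Omega X\ket\Omega-\bra\Omega[\Xi,X]\ket\Omega}\le n^C\delta^2 .
\]
Now $X=K^{T'}BK^{T'}$ for a contraction $B$, and $K^{T'}$ is within $\delta^2$
of $\ket\Omega\bra\Omega$. So $\bra\Omega\Xi X\ket\Omega$ and
$\bra\Omega X\Xi\ket\Omega$ both lie within $O(\delta^2\norm\Xi)$ of
$\ip{\Omega}{\Xi\Omega}\bra\Omega B\ket\Omega$. The commutator term is therefore
negligible, and
\[
\norm{\widetilde X-\bra\Omega X\ket\Omega}\le n^C\delta^2 .
\]
The exponent $C$ comes only from the $T=2\ell$ levels, the $O(n)$ letters and
the at most $n^2$ factors, so it does not depend on $k$. Choose $k\ge C+2$.
Since $\norm{\Lambda\Omega}^2$ is bounded below, the new matrices have error at
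most $\delta$, and so does the estimate of $Z_{i+1}/Z_i$ in relative terms.

Finally, the gates, the matrix products and the functions $\phi(p)$ can all be
computed in polynomial time with error at most $\delta^3$ in operator norm.
These errors enter Lemma~\ref{lem:second} additively, as the truncation errors
do. Each computed factor has norm at most $1+\delta^3$, so $\beta^m$ stays
bounded in the application of Lemma~\ref{lem:product} above. The estimates are
therefore unaffected.
\end{proof}

\section{Colorings and the Potts model}\label{sec:colorings}
Mizgerd states his mixing theorem for colorings without boundary conditions. His
main inequality allows marked vertices, however, and this is enough for us. We
recall it first.

Consider a uniformly random proper coloring of a graph in which some vertices
are \emph{marked}. For a pair $\alpha$ of colors, condition on the set of
vertices with colors in $\alpha$ and on all other colors. Each component of the
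subgraph colored by $\alpha$ then has two colorings, encoded by independent
uniform signs. Let $\hat f_\alpha(S)$ be the Fourier coefficient of a function
$f$ at a set $S$ of components. Let $T_S$ be a smallest component in $S$ that is
a tree with no marked vertex, with ties broken by a fixed order. The operator
$L_\alpha$ multiplies $\hat f_\alpha(S)$ by $1/|T_S|$, or by zero if $S$ contains
no such tree. Sums over $S$ below omit the latter sets. Put
$L=\sum_\alpha L_\alpha$, and let $\partial T$ be the set of edges leaving $T$.

\begin{theorem}[{\cite[Lemma 2.2]{Miz}}]\label{thm:miz}
For proper three-colorings of any three-colorable graph, with any set of marked
vertices, every real function $f$ satisfies
\[
\norm{Lf}^2\ge\E\sum_{\alpha,S}\frac{|T_S|+2-|\partial T_S|}{2|T_S|^2}\,\hat f_\alpha(S)^2 .
\]
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:colorings}]
It suffices to treat lists, and we may assume $q\ge3$. The system is permissive.
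Fix $W$ and $\tau$. To each $v\in W$ attach a marked leaf for each color that is
excluded at $v$ by its list or by $\tau$. In the resulting graph, every vertex
of $W$ has degree at most $q-2$. The distribution $\mu_{W,\tau}$ is that of a
uniform proper $q$-coloring of this graph, conditioned on the colors of the
leaves.

We repeat the computation in the proof of~\cite[Theorem 2.1]{Miz}, keeping the
marks. Operators $L_\alpha$ for disjoint pairs commute and are positive
semidefinite. So, writing $L_\Gamma=\sum_{\alpha\subset\Gamma}L_\alpha$ for a
triple $\Gamma$ of colors,
\[
\norm{Lf}^2\ge\sum_\Gamma\norm{L_\Gamma f}^2-(q-3)\sum_\alpha\norm{L_\alpha f}^2 .
\]
Apply Theorem~\ref{thm:miz} to the subgraph colored by each triple. The total
coefficient of $\hat f_\alpha(S)^2$, with $T=T_S$, is
\[
\frac{(q-2)(|T|+2)-|\partial T|-2(q-3)}{2|T|^2}
=\frac{\sum_{v\in T}(q-\deg v)}{2|T|^2}\ge\frac1{|T|}.
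\]
The equality uses that $T$ is a tree. Hence $L^2\ge L$.

The operator $L$ never changes a marked vertex, so $L^2\ge L$ still holds after
conditioning on the leaves. A function in $\ker L$ is unchanged by recoloring a
single unmarked vertex. Such moves connect the support of $\mu_{W,\tau}$,
because all degrees in $W$ are at most $q-2$. Therefore
$\Var f\le\ip{f}{Lf}$ under $\mu_{W,\tau}$.

Now let $f=\sum_vf_v(x_v)$. Only sets $S=\{T\}$ contribute to $\ip{f}{Lf}$. For
$\alpha=\{i,j\}$, Cauchy--Schwarz gives
\[
\hat f_\alpha(\{T\})^2/|T|\le\tfrac14\sum_{v\in T}\bigl(f_v(i)-f_v(j)\bigr)^2 .
\]
Both $i$ and $j$ have positive marginal at each $v\in T$, and positive marginals
are bounded below. So $\Var f\le C\sum_v\Var f_v(x_v)$, with $C$ depending only
on $q$. By Remark~\ref{rem:SI} the system has a uniform gap, and
Theorem~\ref{thm:main} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:potts}]
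All weights are positive, so the system is permissive and every boundary
condition is feasible. Under the stated assumptions, Boban et
al.~\cite[Theorem 3.3]{Boban} prove \eqref{eq:gap} for every feasible boundary
condition, with $\gamma$ depending only on $\delta$. Apply
Theorem~\ref{thm:main}.
\end{proof}

We end with a comment on the constants. They are built up over the classes
$S_1,S_2,\dots$ in Lemma~\ref{lem:knabe}, and the range of the operators grows
at each class. The resulting exponent is far too large for practical use, and
we have made no attempt to reduce it. Whether the Potts partition function is
also zero-free near $[0,1]$ for $q\ge\Delta+2$, as it is for $q\ge2\Delta$
by~\cite{LSS}, is not settled by our argument.

\end{document}
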